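\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{que}{Question}
\newtheorem{rem}{Remark}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Almost reducibility of pseudo-rotations on $\T^2$]{Almost reducibility of conservative pseudo-rotations on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^\infty$ area-preserving irrational pseudo-rotation of $\T^2$ with bounded mean motion is almost reducible in each of two cases: when it is close to a translation, whatever its rotation vector, and when its rotation vector is not of Brjuno type, whatever its distance to the translations. The conjugacies grow more slowly than any negative power of the error. Bounded mean motion can be relaxed to deviations of order $n^\delta$ with $\delta<1$.

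These maps are therefore $C^\infty$ limits of conjugates of translations, as in the Anosov--Katok method. They are $C^\infty$-rigid at a polynomial rate, and the Diophantine ones are smoothly linearizable. Under bounded mean motion we also show that this form of almost reducibility is equivalent to smooth rigidity. This answers two questions of Wang and Zhang near the translations, and globally for generic rotation vectors.
\end{abstract}
\maketitle

\section{Introduction}

By the theorems of Herman and Yoccoz \cite{He,Yo84}, a smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. This fails for Liouville rotation numbers, but the diffeomorphism is still a $C^\infty$ limit of conjugates of the rotation \cite{Yo95}. On surfaces, Anosov and Katok \cite{AK} used such limits to construct ergodic conservative diffeomorphisms with almost no periodic points. The converse problem is to decide whether a conservative diffeomorphism that rotation theory cannot tell from an irrational rotation must be such a limit; see \cite{FK,Br1}.

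We study this problem on $\T^2=\R^2/\Z^2$. Let $T_\omega$ be the translation by $\omega$. A homeomorphism $f$ isotopic to the identity is a \emph{pseudo-rotation} with rotation vector $\omega$ if $(\tilde f^n(z)-z)/n\to\omega$ uniformly for some lift $\tilde f$. It is \emph{irrational} if $\omega\notin\Q^2$, and \emph{totally irrational} if $1,\omega_1,\omega_2$ are rationally independent. It has \emph{bounded mean motion} if the deviations $\tilde f^n(z)-z-n\omega$ are uniformly bounded. This holds whenever $f$ is semi-conjugate to $T_\omega$ by a map homotopic to the identity. Conversely, J\"ager \cite{J} obtained a semi-conjugacy from bounded mean motion in the conservative totally irrational case. Norton and Sullivan \cite{NS} asked whether smoothness forces the semi-conjugacy to be a homeomorphism. It does not, as Wang and Zhang \cite{WZ} showed for $C^\infty$ maps and Wang and Yang \cite{WY} for analytic maps. So one can only hope for an approximate linearization.

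Two such results hold in the $C^0$ topology. A totally irrational pseudo-rotation of $\T^2$ can be conjugated arbitrarily close to $T_\omega$, by work of Kwapisz \cite{Kw}. A smooth irrational pseudo-rotation of the disc is a uniform limit of periodic maps, by work of Bramham \cite{Br1}. Other results concern \emph{$C^s$-rigidity}, the existence of $n_j\to\infty$ with $f^{n_j}\to\id$ in $C^s$. On the disc, Bramham \cite{Br2} proved $C^0$-rigidity for very Liouville rotation numbers, and Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} proved smooth rigidity for non-Brjuno ones. On $\T^2$, Wang and Zhang proved smooth rigidity under bounded mean motion when $\omega$ is super-Liouvillean. Chang, Wang and Zhou \cite{CWZ} recently gave quantitative versions, allowing deviations that grow like a power of $n$, and applied them to Sarnak's conjecture.

A conservative $C^\infty$ pseudo-rotation is \emph{almost reducible} if $H_nfH_n^{-1}\to T_\omega$ in $C^\infty$ for some area-preserving diffeomorphisms $H_n$. As reported in \cite{WZ}, Avila and Krikorian have announced that pseudo-rotations of the disc close to rotations are almost reducible. Wang and Zhang asked whether conservative pseudo-rotations of $\T^2$ with bounded mean motion are always rigid, and whether the totally irrational ones are almost reducible \cite[Questions 2 and 4]{WZ}. They singled out the local version of the second question. To state our answers we need two definitions.

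\begin{defn}
For $\kappa\ge1$ and $\delta\in[0,1)$, let $\cP(\kappa,\delta)$ be the set of $C^\infty$ area-preserving diffeomorphisms $f$ of $\T^2$, isotopic to the identity, for which there are a lift $\tilde f$ and a vector $\omega\in\R^2\setminus\Q^2$ with
\[
|\tilde f^n(z)-z-n\omega|\le\kappa n^\delta\qquad\text{for all }z\in\R^2,\ n\ge1.
\]
\end{defn}

Bounded mean motion is the case $\delta=0$. We write $\|H\|_s$ for the $C^{s-1}$ norm of $DH$.

\begin{defn}
A map $f\in\cP(\kappa,\delta)$ is \emph{strongly almost reducible} if, for all integers $s,A\ge1$, there are arbitrarily small $\eta>0$ and $C^\infty$ area-preserving diffeomorphisms $H$, isotopic to the identity, such that
\[
d_{C^s}(HfH^{-1},T_\omega)\le\eta\qquad\text{and}\qquad\|H\|_s,\ \|H^{-1}\|_s\le\eta^{-1/A}.
\]
\end{defn}

Our first theorem involves no arithmetic condition beyond $\omega\notin\Q^2$.

\begin{thm}\label{local}
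For every $\delta\in[0,1)$ there are an integer $r$ and a constant $c>0$ with the following property. If $f\in\cP(\kappa,\delta)$ is within $C^r$ distance $c/\kappa$ of a translation, then $f$ is strongly almost reducible.
\end{thm}

The second involves no closeness condition. Let $q_0<q_1<\cdots$ be the denominators of the best rational approximations of $\omega$ (see Section \ref{sec:rat}). We say that $\omega$ is of \emph{non-Brjuno type} if $\sum_k q_k^{-1}\ln q_{k+1}=\infty$. This class contains the super-Liouvillean vectors of \cite{WZ}, so it is topologically generic.

\begin{thm}\label{global}
Every $f\in\cP(\kappa,\delta)$ whose rotation vector is of non-Brjuno type is strongly almost reducible.
\end{thm}

The control on the conjugacies has the following consequences.

\begin{cor}\label{cons}
Let $f\in\cP(\kappa,\delta)$ be strongly almost reducible.
\begin{enumerate}
\item In the $C^\infty$ topology, $f$ is a limit of area-preserving conjugates of $T_\omega$, and also of periodic area-preserving diffeomorphisms.
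\item For every $s$ and every $\gamma<1/2$, we have $d_{C^s}(f^{q_k},\id)\le q_k^{-\gamma}$ for infinit.ely many $k$. In particular, $f$ is $C^\infty$-rigid.
\item If $\omega$ is Diophantine, then $f$ is smoothly conjugate to $T_\omega$, and every semi-conjugacy to $T_\omega$ homotopic to the identity is a diffeomorphism.
\item $f$ satisfies Sarnak's M\"obius disjointness conjecture.
\end{enumerate}
\end{cor}

\begin{rem}
The exponent $1/2$ is optimal, already for translations. In (3), the neighbourhood given by Theorem \ref{local} does not depend on the Diophantine constants, unlike the one given by KAM theory. Almost reducibility cannot be improved to topological conjugacy in either theorem. Indeed, Theorem \ref{global} applies to the example of \cite[Theorem 5]{WZ}, Theorem \ref{local} applies to some of its iterates, and none of these maps is linearizable \cite[Section 1.1]{WZ}.
\end{rem}

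The third theorem characterizes strong almost reducibility for every rotation vector. Let $Z(f)$ be the centralizer of $f$ among the $C^\infty$ area-preserving diffeomorphisms isotopic to the identity. Let $\rho:Z(f)\to\R^2/\Z^2$ be the continuous homomorphism given by the mean displacement of a lift.

\begin{thm}\label{equiv}
There is an integer $r$ such that, for every $\kappa$ and every $f\in\cP(\kappa,0)$, the following are equivalent:
\begin{enumerate}
\item $f$ is strongly almost reducible;
\item $f$ is $C^\infty$-rigid;
\item $\|f^n\|_r$ does not tend to infinity;
\item $\|f^{q_k}\|_r\le q_k^{1/200}$ for infinitely many $k$.
\end{enumerate}
If $\omega$ is totally irrational, they are also equivalent to
\begin{enumerate}
\item[(5)] $\rho(Z(f))$ is uncountable.
\end{enumerate}
\end{thm}

The proofs are by induction on return times. Suppose that an iterate $g$ of $f$ is close to the identity and that its derivatives are not too large. We first bound the displacement of $g$, from above and from below, by powers of its rotation vector. The upper bound follows the line of \cite{AFLXZ,WZ,CWZ}. The idea of using such an estimate as an a priori bound in an inductive scheme is due to Avila and Krikorian; we have not seen their proof. The lower bound lets us straighten, with polynomial estimates, the vector field that interpolates the orbits of $g$ in the sense of Gelfreich and Vieiro \cite{GV}. In the new coordinates $f$ is described, up to a tiny error, by a real cocycle over $T_\omega$. Averaging this cocycle gives an approximate conjugacy. Dirichlet's theorem then supplies a much closer return, as in Lochak's approach to averaging \cite{Lo}. Each step starts again from the original coordinates, so the successive conjugacies are never composed.

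\subsection{Open problems}
We do not settle the questions of Wang and Zhang for maps that have a Brjuno rotation vector and are far from the translations. Theorem \ref{equiv} only reduces that case to the growth of derivatives. We have not tried to optimize any constant, and the following questions remain.

\begin{que}
What is the least $r$ in Theorem \ref{local}, and what is the largest exponent that can replace $1/200$ in Theorem \ref{equiv}?
\end{que}

\begin{que}
If $f$ is real-analytic in Theorem \ref{local}, does the approximation in Corollary \ref{cons}(1) hold on a fixed complex neighbourhood of $\T^2$?
\end{que}

Section \ref{sec:pre} contains notation and standard facts. The two displacement estimates are proved in Section \ref{sec:disp}. Section \ref{sec:key} proves Proposition \ref{key}, which is the core of the paper. We deduce Theorems \ref{local} and \ref{global} in Section \ref{sec:main}, and Corollary \ref{cons} and Theorem \ref{equiv} in Section \ref{sec:last}.

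\section{Preliminaries}\label{sec:pre}

\subsection{Norms and moderate sequences}
From now on we work in $\R^2$ and use the same letter for a diffeomorphism of $\T^2$ and a chosen lift. A \emph{torus map} is a $C^\infty$ map $h:\R^2\to\R^2$ such that $h-\id$ is $\Z^2$-periodic. If $\det Dh>0$, then $h$ induces a covering of degree one, so it is a diffeomorphism. We put
\[
|u|_s=\max_{i\le s}\sup|D^iu|,\qquad \|h\|_s=|Dh|_{s-1},\qquad (x,y)^\perp=(-y,x),\qquad v\wedge w=\langle v^\perp,w\rangle.
\]
For periodic $u$ we have the interpolation inequality
\begin{equation}\label{interp}
|u|_s\le C_t\,|u|_0^{1-s/t}\,|u|_t^{s/t},\qquad 0\le s\le t.
\end{equation}

Consider a sequence of periodic functions $u$ and a sequence of numbers $L\to\infty$; we omit the index. We call $u$ \emph{$L$-moderate} if $|u|_s=O(L^{s+1})$ for each fixed $s$. A sequence of torus maps $h$ is $L$-moderate if $h-\id$ is. By the formulas of Leibniz and Fa\`a di Bruno, there is an absolute constant $C$ such that sums, products, compositions and first derivatives of $L$-moderate sequences are $L^C$-moderate. The same holds for $1/u$ if $u\ge1/L$, and for $h^{-1}$ if $\det Dh\ge1/L$. If $u$ is $L$-moderate, then $|\hat u(k)|=O(L^{s+1}|k|^{-s})$ for each $s$, and hence
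\begin{equation}\label{tail}
\sum_{|k|>L^2}|k|\,|\hat u(k)|=O(L^{-t})\qquad\text{for every }t.
\end{equation}

\subsection{Derivatives of iterates}

\begin{lem}\label{iter}
Let $G:\R^2\to\R^2$ be smooth and let $s\ge1$.
\begin{enumerate}
\item There is $C_s$ such that, if $|G-T_v|_s\le\gamma$ and $C_sn\gamma\le1$, then $|G^n-T_{nv}|_s\le C_sn\gamma$.
\item Suppose that $\|G\|_k\le ML^k$ for $k\le s$, and that $|DG^i|_0\le L$ for $0\le i\le N$, where $N\le L$. Then $\|G^i\|_s\le C(s,M)L^{5s-4}$ for $0\le i\le N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $u=G-T_v$. If $|G^i-T_{iv}|_s\le1$, then $|u\circ G^i|_s\le C_s\gamma$. Since $G^n-T_{nv}=\sum_{i<n}u\circ G^i$, the claim follows by induction on $n$.

(2) We argue by induction on $s$, the case $s=1$ being the hypothesis. For $s\ge2$ write $D^sG^{i+1}=(DG\circ G^i)D^sG^i+R_i$. Here $R_i$ is a sum of terms $(D^kG\circ G^i)(D^{s_1}G^i,\dots,D^{s_k}G^i)$ with $k\ge2$ and $\sum s_l=s$. Each is at most $CL^kL^{5s-4k}\le CL^{5s-6}$. Thus $D^sG^i=\sum_{j<i}(DG^{i-1-j}\circ G^{j+1})R_j$ is at most $CL^{5s-4}$.
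\end{proof}

\subsection{Rational approximations}\label{sec:rat}
Let $\|\cdot\|_{\T^2}$ be the distance to $\Z^2$ and $\|\cdot\|_\T$ the distance to $\Z$. For $\omega\notin\Q^2$, put $q_0=1$ and let $q_{k+1}$ be the least $q>q_k$ with $\|q\omega\|_{\T^2}<\|q_k\omega\|_{\T^2}$. Write $e_k=q_k\omega-p_k$ with $p_k\in\Z^2$ and $|e_k|=\|q_k\omega\|_{\T^2}$. Then
\begin{equation}\label{dir}
\frac1{2q_{k+1}}\le\|q_k\omega\|_{\T^2}\le\frac{2}{\sqrt{q_{k+1}}}.
\end{equation}
The right inequality is Dirichlet's theorem. The left one holds because $q_{k+1}e_k-q_ke_{k+1}$ is a non-zero integer vector. It shows that a super-Liouvillean vector, one with $\liminf n^{-1}\ln\|n\omega\|_{\T^2}=-\infty$, is of non-Brjuno type.

The vectors $e_j$ with $q_k\le q_j<2q_k$ have norm at most $|e_k|$ and mutual distances greater than $|e_k|$. So there are at most nine of them, and $q_k$ grows at least exponentially.

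\subsection{Franks' Lemma}

\begin{lem}[\cite{Fr}]\label{franks}
Let $g$ be an orientation-preserving homeomorphism of $\R^2$. Let $D_i$, $i\in\Z/k\Z$, be open discs, any two of which are equal or disjoint, with $g(D_i)\cap D_i=\emptyset$. If for each $i$ some positive iterate of $D_i$ meets $D_{i+1}$, then $g$ has a fixed point.
\end{lem}

\section{Two estimates on the displacement}\label{sec:disp}

In this section $g$ is an area-preserving torus map such that
\begin{equation}\label{devg}
|g^n-T_{n\nu}|_0\le Kn^\delta\quad(n\ge1),\qquad\text{where }K\ge1,\ \ 0<|\nu|\le1,\ \ 0\le\delta<1.
\end{equation}
In particular, $g$ has no fixed point in $\R^2$.

\begin{prop}\label{upper}
We have $|g-\id|_0\le32K^2\,|Dg|_0\,|\nu|^{(1-\delta)/6}$.
\end{prop}

\begin{proof}
Put $r=4K|\nu|^{(1-\delta)/6}$, so that the right side equals $8Kr|Dg|_0$. Note that $|Dg|_0\ge1$. If $r>1/4$, we are done because $|g-\id|_0\le2K$. If $r\le1/4$, it suffices to show that every open disc $D$ of radius $r$ meets $g(D)$, since its centre then moves by at most $(1+|Dg|_0)r$. Suppose that $g(D)\cap D=\emptyset$.

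For almost every $z\in D$, let $n(z)\ge1$ be the first return time to $D+\Z^2$. Write $g^{n(z)}(z)=g_D(z)+l(z)$ with $g_D(z)\in D$ and $l(z)\in\Z^2$. The map $g_D$ preserves area. Let $U\subset\T^2$ be the union of the iterates of the projection of $D$. Kac's formula, applied to the functions $1$ and $g-\id$, gives
\[
\int_Dn=|U|\le1,\qquad\int_Dl=\int_U(g-\id)=|U|\,\nu.
\]
The last equality follows from \eqref{devg} and the invariance of $U$. We also have $1+|l|\le n|\nu|+3Kn^\delta$.

No non-empty sum of values of $l$, repetitions allowed, is zero. Otherwise the corresponding integer translates of $D$ would satisfy the hypothesis of Lemma \ref{franks}. As the values are integer vectors, $0$ is not in their convex hull. So there is a unit vector $\xi$ with $\langle\xi,l\rangle\ge0$ almost everywhere.

Let $N=|\nu|^{-1/3}$ and $R=4KN$, so that $1+|l|\le R$ wherever $n\le N$. Split $D$ into
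\[
D_1=\{n>N\},\qquad D_2=\Big\{n\le N,\ \langle\xi,l\rangle\ge\frac1{2R}\Big\},\qquad D_3=D\setminus(D_1\cup D_2).
\]
We have $\int_{D_1}(1+|l|)\le|\nu|+3KN^{\delta-1}$. Since $\int_D\langle\xi,l\rangle\le|\nu|$, we have $|D_2|\le2R|\nu|$, and so $\int_{D_2}(1+|l|)\le2R^2|\nu|$. Any two values $l,l'$ taken on $D_3$ satisfy $|l\wedge l'|<1$, so they are parallel. By the previous paragraph they are non-zero and point the same way. Hence
\[
|D_3|\le\Big|\int_{D_3}l\,\Big|\le|\nu|+\int_{D_1\cup D_2}|l|.
\]
Altogether $|D|\le2|\nu|+3KN^{\delta-1}+2R^2|\nu|\le37K^2|\nu|^{(1-\delta)/3}<\pi r^2$, a contradiction.
\end{proof}

\begin{prop}\label{lower}
There is an absolute constant $c>0$ such that, if moreover $|g-\id|_2\le1$, then
\[
|g(z)-z|\ge c\,\big(|\nu|/2K\big)^{6/(1-\delta)}\qquad\text{for every }z\in\R^2.
\]
\end{prop}

\begin{proof}
Let $w=g(z)-z$ and $r=|w|>0$. We may assume that $r$ is smaller than a suitable absolute constant. Write $g(z+y)=z+w+My+R(y)$, where $\det M=1$, $|M-I|\le1$ and $|R(y)|\le|y|^2$.

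Suppose that $|\det(M-I)|\ge r^{1/3}$. Then $|(M-I)^{-1}|\le r^{-1/3}$, and $y\mapsto-(M-I)^{-1}(w+R(y))$ maps the closed disc of radius $r^{1/2}$ into itself. Brouwer's theorem then gives a fixed point of $g$, which is impossible.

Hence $|2-\operatorname{tr}M|=|\det(M-I)|<r^{1/3}$, and the eigenvalues $\lambda_1,\lambda_2$ of $M$ are within $2r^{1/6}$ of $1$. The formula $M^n=\lambda_1^nI+\big(\sum_{i<n}\lambda_1^i\lambda_2^{n-1-i}\big)(M-\lambda_1I)$ shows that $|M^n|\le C(n+1)$ for $n\le r^{-1/6}$. The vectors $y_n=g^n(z)-z$ satisfy
\[
y_n=\sum_{i<n}M^{n-1-i}(w+R(y_i)).
\]
By induction, $|y_n|\le2Cn^2r\le r^{1/2}$ for $n\le r^{-1/6}$. Taking $n=\lfloor r^{-1/6}\rfloor$ in \eqref{devg}, we get $n|\nu|\le2Kn^\delta$. Thus $r^{-1/6}\le2(2K/|\nu|)^{1/(1-\delta)}$.
\end{proof}

\section{From a close return to an approximate conjugacy}\label{sec:key}

We fix $\delta\in[0,1)$. During the induction the conjugacies need not preserve area.

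\begin{defn}
Let $A\ge1$, $0<\eta<1$ and $L=\eta^{-1/A}$. A torus map $f$ with rotation vector $\omega$ is \emph{$(\eta,A)$-reducible} if there is a torus map $h$ such that $h-\id$ is a trigonometric polynomial with frequencies $|k|\le L$, and
\[
|h-\id|_0\le L,\qquad\det Dh\ge1/L,\qquad|h\circ f-T_\omega\circ h|_0\le\eta.
\]
\end{defn}

\begin{prop}\label{key}
For every integer $A\ge1$ there are an integer $r=r(A)$ and $\eps_0(A)>0$ with the following property. Let $f,g$ be commuting area-preserving torus maps. Suppose that there are $\omega\in\R^2$, $\nu\in\R^2\setminus\{0\}$ and $0<\eps\le\eps_0(A)$ such that
\begin{enumerate}
\item[(a)] $|f^n-T_{n\omega}|_0\le\eps^{-10}n^\delta$ and $|g^n-T_{n\nu}|_0\le\eps^{-10}n^\delta$ for all $n\ge1$;
\item[(b)] $|g-\id|_0\le\eps$;
\item[(c)] $\|f\|_s\le\eps^{-s/10}$ and $\|g\|_s\le\eps^{-s/10}$ for $1\le s\le r$.
\end{enumerate}
Then $f$ is $(\eta,A)$-reducible for some $\eta\le\eps^A$.
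\end{prop}

The proof occupies the rest of this section.

\subsection{Conventions and a priori bounds}
Suppose that the statement fails for some $A$. Then there is a sequence of counterexamples $(f,g,\omega,\nu,\eps)$ whose $j$-th term has $r=j$ and $\eps\le1/j$. We omit the index, and all estimates are meant as $j\to\infty$. In particular, (c) is available for every fixed $s$. Changing the lift, we may assume that $\omega\in[0,1)^2$. Decreasing $\eps$ preserves (a) and (c) and strengthens the conclusion, so we may assume that $|g-\id|_0=\eps$.

Two large integers $B$ and $m$ will be chosen in terms of $A$, in this order. The letter $C$ denotes constants that depend \emph{only on $\delta$}. The constants implied by $O(\cdot)$ may also depend on $A$, $B$, $m$ and the order of differentiation. We say \emph{moderate} for $\eps^{-C}$-moderate. A function is \emph{negligible} if it is uniformly $O(\eps^{m-C})$.

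Put $u=g-\id$, $\lambda=\eps^{1/10}$ and $\varrho=\eps^{2/5}$. By \eqref{interp} with $t=2s$,
\begin{equation}\label{u}
|u|_s=O(\eps^{1/2}\lambda^{-s})=O(\varrho\lambda^{1-s})\qquad\text{for every }s.
\end{equation}
In particular $|u|_2\to0$. The mean of $u$ is $\nu$, so $|\nu|\le\eps$. Proposition \ref{upper} and then Proposition \ref{lower}, with $K=\eps^{-10}$, give
\begin{equation}\label{apriori}
|\nu|\ge\eps^C\qquad\text{and}\qquad|u(z)|\ge\eps^C\quad\text{for all }z.
\end{equation}

\subsection{An almost invariant vector field}
Let $\Delta\psi=\psi\circ g-\psi$ and $u_k=\Delta^{k-1}u$. Since $\Delta\psi(z)=\int_0^1D\psi(z+tu(z))\,u(z)\,dt$, induction from \eqref{u} gives $|u_k|_s=O(\varrho^k\lambda^{1-s})$. Put $d=3m$ and
\[
P_t=\id+\sum_{k=1}^d\binom tk u_k,\qquad X=\partial_tP_t\big|_{t=0}=\sum_{k=1}^d\frac{(-1)^{k-1}}k\,u_k.
\]
By Newton's formula, $P_i=g^i$ for $i=0,\dots,d$. For $t\in[0,d]$ and $k\ge1$ we have $\partial_t^kP_t=O(\lambda\varrho^k)$ and $\partial_t^kDP_t=O(\varrho^k)$.

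Let $G$ be $f$ or $g$, and fix $z$. The functions
\[
t\mapsto\det DP_t(z)-1\qquad\text{and}\qquad t\mapsto G(P_t(z))-P_t(G(z))
\]
vanish at $t=0,\dots,d$, because $g$ preserves area and commutes with $G$. Their derivatives of order $d+1$ are $O(\varrho^{d+1})$ on $[0,d]$. For the second function this follows from Fa\`a di Bruno's formula, the bound $\|G\|_k\le\lambda^{-k}$, and the fact that $P_t(G(z))$ has degree at most $d$ in $t$. By Rolle's theorem, their first derivatives at $t=0$ are also $O(\varrho^{d+1})$. That is,
\begin{equation}\label{X}
\dv X=O(\eps^m),\qquad DG\cdot X-X\circ G=O(\eps^m).
\end{equation}

We can write $X=u+\Delta w$ with $w$ periodic and $|w|_1=O(\varrho)$. Hence $X$ has mean $\nu$, we have $|X(z)|\ge|u(z)|/2$ for all $z$, and by (a)
\begin{equation}\label{sumX}
\sum_{i<n}X\circ g^i=g^n-\id+w\circ g^n-w=n\nu+O(\eps^{-10}n^\delta).
\end{equation}
Let $\Gamma$ be the Green function of the Laplacian on $\T^2$; its gradient is integrable. Define
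\[
v=\nu/|\nu|,\qquad Y=|\nu|^{-1}\big(X-\nabla\Gamma*\dv X\big).
\]
The field $Y$ is moderate and divergence-free, and has mean $v$. The difference $Y-X/|\nu|$ is negligible. By \eqref{apriori}, \eqref{X} and \eqref{sumX}, there is an integer $N_1=\lceil\eps^{-C}\rceil$ such that
\begin{equation}\label{Y}
|Y|\ge\eps^C,\qquad DG\cdot Y-Y\circ G\ \text{ is negligible},\qquad\frac1{N_1}\sum_{i<N_1}Y\circ g^i=v+o(1).
\end{equation}

\subsection{Straightening the vector field}
Let $M(z)$ be the matrix with columns $Y(z)$ and $Y(z)^\perp/|Y(z)|^2$. It has determinant $1$ and norm at most $\eps^{-C}$. By \eqref{Y} and $\det Dg=1$,
\[
M(g(z))^{-1}Dg(z)M(z)=\begin{pmatrix}1&\beta(z)\\0&1\end{pmatrix}+\text{negligible},\qquad|\beta|\le\eps^{-C}.
\]
After conjugation by $\mathrm{diag}(N_1\eps^{-C},1)$, each of these matrices is $I+O(1/N_1)$. Hence $|Dg^i|_0\le\eps^{-C}$ for $i\le N_1$. By Lemma \ref{iter}(2) and (a), the maps $g^i$ with $i\le N_1$ are uniformly moderate. By telescoping, $Dg^i\cdot Y-Y\circ g^i$ is negligible for these $i$. So the function
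\[
\tau=\frac1{N_1}\sum_{i<N_1}\langle g^i-i\nu,v\rangle
\]
satisfies $d\tau(Y)=1+o(1)$, and $\tau(z)-\langle z,v\rangle$ is periodic and moderate.

Since $Y$ is divergence-free, there is a function $E$ with $\nabla E=Y^\perp$ such that $E(z)-\langle z,v^\perp\rangle$ is periodic with mean zero. Thus $dE(\xi)=Y\wedge\xi$. By \eqref{Y} and $\det Df=1$, the periodic function $E\circ f-E$ has negligible gradient. Its mean is $\langle\omega,v^\perp\rangle$, because $f$ preserves area and $f-\id$ has mean $\omega$. Hence $E\circ f-E-\langle\omega,v^\perp\rangle$ is negligible.

The torus map $\Phi=\tau v+Ev^\perp$ is moderate, and
\[
\det D\Phi=d\tau(Y)=1+o(1),\qquad D\Phi\cdot Y=d\tau(Y)\,v.
\]
So $\Phi$ is a diffeomorphism with moderate inverse, and it carries $Y$ to $v/b$ for a moderate function $b$ with $2/3\le b\le3/2$. Write
\[
F=\Phi f\Phi^{-1}=\id+\omega+\theta v+\theta'v^\perp.
\]
The functions $\theta,\theta'$ are moderate, and $\theta'$ is negligible. By \eqref{Y}, the field $DF\cdot(v/b)-v/(b\circ F)$ is negligible. Taking its component along $v$, we find that
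\begin{equation}\label{b}
b\big(z+\omega+\theta(z)v\big)\big(1+\partial_v\theta(z)\big)-b(z)\quad\text{is negligible}.
\end{equation}
Finally, (a) gives $|F^n-T_{n\omega}|_0\le\eps^{-C}n^\delta$ for all $n\ge1$.

\subsection{A cocycle over the translation}
Let
\[
\ell(z,t)=\int_0^tb(z+t'v)\,dt',\qquad\varphi(z)=\ell(z+\omega,\theta(z)),\qquad S_n\varphi=\sum_{i<n}\varphi\circ T_{i\omega}.
\]
Thus $\ell(z,t)$ is the time that the flow of $v/b$ takes to go from $z$ to $z+tv$. The function $\varphi$ is periodic and moderate. Differentiating and using \eqref{b}, we get
\begin{equation}\label{dphi}
\partial_v\varphi=b-b\circ T_\omega+\text{negligible}.
\end{equation}
We have $\ell(z+\omega,t+\theta(z+tv))=\ell(z+\omega,t)+\varphi(z+tv)$. Integrating \eqref{dphi} from $z$ to $z+tv$ therefore gives
\begin{equation}\label{cocycle}
\ell\big(z+\omega,\,t+\theta(z+tv)\big)=\ell(z,t)+\varphi(z)+|t|\,O(\eps^{m-C}).
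\end{equation}

Write $F^n(z)=z+n\omega+t_nv+t_n'v^\perp$. Then $|t_n|\le\eps^{-C}n^\delta$ and $t'_n=nO(\eps^{m-C})$. It follows that
\[
t_{n+1}=t_n+\theta(z+n\omega+t_nv)+nO(\eps^{m-C}).
\]
Applying \eqref{cocycle} at the points $z+i\omega$ and summing, we obtain $S_n\varphi(z)=\ell(z+n\omega,t_n)+n^2O(\eps^{m-C})$. So there is $L_0=\eps^{-C}$, with $C\ge1$, such that $\Phi$, $b$ and $\varphi$ are $L_0^{1/2}$-moderate and
\begin{equation}\label{sums}
|S_n\varphi|_0\le L_0\,n^\delta\qquad\text{for }1\le n\le\eps^{-m/3}.
\end{equation}

Put $B'=4+B/(1-\delta)$ and $L_{i+1}=L_i^{B'}$ for $0\le i\le3$. We now choose $m$ so large that $L_4\le\eps^{-m/3}$ and that all negligible functions above are $O(\eps^{2m/3})$. They are then $O(L_4^{-2})$.

\begin{lem}\label{gap}
There is $L\in\{L_0,\dots,L_3\}$ such that $|S_n\varphi|_0=O(L^4)$ for all $n\le L^B$.
\end{lem}

\begin{proof}
Let $V_i\subset\R^3$ be the span of the vectors $(k,l)\in\Z^2\times\Z$ with $|k|\le L_0$ and $|\langle k,\omega\rangle+l|\le1/L_i$. These generators have norm $O(L_0)$. Since $V_0\supset\dots\supset V_4$, we have $V_i=V_{i+1}$ for some $i\le3$. Put $L=L_i$. By Cramer's rule, each generator of $V_i$ is a combination of at most three generators of $V_{i+1}$ with coefficients $O(L_0^3)$. So every $k$ with $|k|\le L_0$ satisfies
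\[
\|\langle k,\omega\rangle\|_\T>1/L\qquad\text{or}\qquad\|\langle k,\omega\rangle\|_\T=O(L^{3-B'}).
\]
In the first case, the $k$-th Fourier coefficient of $S_n\varphi$ has modulus at most $L|\hat\varphi(k)|\le L^2$ for all $n$. In the second case, take $n_*=\lfloor L^{B'-4}\rfloor\le L_4$. The $k$-th coefficient of $S_{n_*}\varphi$ is $(1+o(1))\,n_*\hat\varphi(k)$, so \eqref{sums} gives
\[
|\hat\varphi(k)|\le2L_0n_*^{\delta-1}=O(L^{1-B}).
\]
The $k$-th coefficient of $S_n\varphi$ is then $O(L)$ for $n\le L^B$. There are $O(L^2)$ frequencies with $|k|\le L_0$. By \eqref{tail}, the other frequencies contribute $O(1)$ to $S_n\varphi$ for $n\le L^B$.
\end{proof}

\subsection{The conjugacy}
Let $L$ be given by Lemma \ref{gap}, and put
\[
N=\lfloor L^B\rfloor,\qquad\psi=-\frac1N\sum_{n<N}S_n\varphi.
\]
Then $|\psi|_0=O(L^4)$ and $|\psi|_t\le N|\varphi|_t=O(L^{B+1+t})$. By \eqref{interp} with $t=(B+1)s$, we get $|\psi|_s=O(L^{5+s})$. Hence $\psi$ is $L^5$-moderate, with an exponent that does not depend on $B$. By Lemma \ref{gap} and \eqref{dphi},
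\begin{gather}
\psi\circ T_\omega-\psi=\varphi-S_N\varphi/N=\varphi+O(L^{4-B}),\label{coh}\\
b+\partial_v\psi=\frac1N\sum_{n<N}b\circ T_{n\omega}+O(NL_4^{-2})\ge\frac12.\label{pos}
\end{gather}

Define a periodic function $\sigma$ by $\ell(z,\sigma(z))=\psi(z)$, and put $\Theta=\id+\sigma v$. Then $|\sigma|_0=O(L^4)$. On the region $|t|\le L^5$, the map $(z,t)\mapsto(z,\ell(z,t))$ has Jacobian in $[2/3,3/2]$, and its derivatives of order $s$ are $O(L^{s+6})$. Inverting it shows that $\sigma$ is $L^C$-moderate. Differentiating the definition of $\sigma$ along $v$ gives $(b\circ\Theta)(1+\partial_v\sigma)=b+\partial_v\psi$. So \eqref{pos} yields
\[
\det D\Theta=1+\partial_v\sigma\ge1/3,
\]
and $\Theta$ is a diffeomorphism with $L^C$-moderate inverse.

Up to a negligible error, $F(\Theta(z))=z+\omega+t'v$ with $t'=\sigma(z)+\theta(\Theta(z))$. By \eqref{cocycle} and \eqref{coh},
\[
\ell(z+\omega,t')=\psi(z)+\varphi(z)+O(L^4L_4^{-2})=\ell(z+\omega,\sigma(z+\omega))+O(L^{4-B}).
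\]
Since $\partial_t\ell\ge2/3$, we conclude that $F\circ\Theta=\Theta\circ T_\omega+O(L^{4-B})$.

Let $h_1=\Theta^{-1}\circ\Phi$. We have shown that there is an integer $C_1\ge1$, depending only on $\delta$, such that $h_1$ is $L^{C_1}$-moderate and
\[
\det Dh_1\ge L^{-C_1},\qquad|h_1\circ f-T_\omega\circ h_1|_0=O(L^{C_1-B}).
\]
Let $h-\id$ be the truncation of the Fourier series of $h_1-\id$ to $|k|\le L^{2C_1}$. By \eqref{tail}, $|h-h_1|_1=O(L^{-t})$ for every $t$. As $C_1$ does not depend on $B$ or $m$, we may take $B=6AC_1$ from the outset. Put $\eta=L^{-B/2}$, so that $\eta^{-1/A}=L^{3C_1}$ and $\eta\le\eps^A$. For large $j$, the map $h$ shows that $f$ is $(\eta,A)$-reducible. This contradicts the choice of the sequence and proves Proposition \ref{key}.\qed

\section{Proofs of Theorem \ref{local} and Theorem \ref{global}}\label{sec:main}

\subsection{The induction}
The next lemma shows that the conclusion of Proposition \ref{key} gives back its hypothesis.

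\begin{lem}\label{return}
There is an absolute integer $A_0\ge14$ with the following property. For all $r,M\ge1$ there is $\eta_0>0$ such that, if $f\in\cP(\kappa,\delta)$ satisfies $\|f\|_{2r}\le M$ and is $(\eta,A_0)$-reducible with $\eta\le\min(\eta_0,1/\kappa)$, then for some $q\ge1$ and $p\in\Z^2$ the maps $f$ and $g=f^q-p$ satisfy \textup{(a)}, \textup{(b)} and \textup{(c)} with $\eps=\eta^{1/7}$.
\end{lem}

\begin{proof}
Here $C_0,C_0'$ are absolute constants, and implied constants depend on $r$ and $M$. Let $h$ be the reducing map, $L=\eta^{-1/A_0}$ and $F=hfh^{-1}$. By Bernstein's inequality and the chain rule, $\|h\|_s$, $\|h^{-1}\|_s$ and $\|F\|_s$ are $O(L^{C_0s})$ for $1\le s\le2r$. Since $|F-T_\omega|_0\le\eta$, \eqref{interp} gives
\[
|F-T_\omega|_s=O(\eta^{1/2}L^{C_0s})\qquad\text{for }s\le r.
\]
Put $\lambda=L^{-C_0}$ and $G(z)=\lambda^{-1}F(\lambda z)$. If $A_0$ is large and $\eta$ is small, then $|G-T_{\omega/\lambda}|_r\le\eta^{2/5}$.

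Let $q$ be the largest $q_k\le\eta^{-1/3}$. By \eqref{dir}, there is $p\in\Z^2$ such that $\nu=q\omega-p\ne0$ satisfies $|\nu|\le2\eta^{1/6}$. Lemma \ref{iter}(1) gives $\|G^q\|_r\le2$, so $\|F^q\|_s\le2\lambda^{1-s}$ for $s\le r$. Since $g=h^{-1}\circ(F^q-p)\circ h$, we obtain
\[
\|g\|_s=O(L^{C_0's})\quad(s\le r),\qquad|g-\id|_0\le|Dh^{-1}|_0\,(q\eta+|\nu|)=O(L^{C_0}\eta^{1/6}).
\]
This gives (b) and (c) if $A_0$ is large and $\eta$ is small. Finally, (a) holds because $\kappa q^\delta\le\eta^{-4/3}\le\eps^{-10}$.
\end{proof}

We restore the preservation of area only once, at the end.

\begin{lem}\label{area}
Let $f\in\cP(\kappa,\delta)$. Suppose that for every $A$ there are arbitrarily small $\eta$ for which $f$ is $(\eta,A)$-reducible. Then $f$ is strongly almost reducible.
\end{lem}

\begin{proof}
Fix $A$, take a sequence $\eta\to0$ with reducing maps $h$, and put $L=\eta^{-1/A}$. Here $C$ denotes absolute constants. The map $F=hfh^{-1}$ and the function $J=\det D(h^{-1})$ are $L^C$-moderate, and $J\ge L^{-C}$ has mean $1$. By \eqref{interp}, $|F-T_\omega|_1=O(L^C\eta^{1/2})$. Since $(J\circ F)\det DF=J$, it follows that
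\[
|J\circ T_\omega-J|_0=O(L^C\eta^{1/2}).
\]
We use the triangular map of Knothe. Put $\bar J(x)=\int_0^1J(x,y)\,dy$ and $\Psi(x,y)=(x+\alpha(x),y+\beta(x,y))$, where
\[
\alpha'=\bar J-1,\quad\int_0^1\alpha\,dx=0,\qquad\partial_y\beta=J/\bar J-1,\quad\int_0^1\beta\,dy=0.
\]
Then $\Psi$ is an $L^C$-moderate torus map with $\det D\Psi=J$. The assignment $J\mapsto(\alpha,\beta)$ commutes with translations, and it is $L^C$-Lipschitz in the $C^0$ norm on densities between $L^{-C}$ and $L^C$. Hence $|\Psi\circ T_\omega-T_\omega\circ\Psi|_0=O(L^C\eta^{1/2})$.

The map $H=\Psi\circ h$ preserves area, $H$ and $H^{-1}$ are $L^C$-moderate, and $|HfH^{-1}-T_\omega|_0=O(L^C\eta^{1/2})$. By \eqref{interp},
\[
|HfH^{-1}-T_\omega|_s=O(L^{C(s+1)}\eta^{1/4}),\qquad\|H^{\pm1}\|_s=O(L^{C(s+1)}).
\]
Given $s$ and $A'$, take $A>20A'C(s+1)$. For small $\eta$, these quantities are at most $\eta^{1/5}$ and $(\eta^{1/5})^{-1/A'}$ respectively.
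\end{proof}

Put $r_0=r(A_0)$. This integer depends only on $\delta$.

\begin{prop}\label{crit}
For every $M\ge1$ there is $\eta_1=\eta_1(M,\delta)\in(0,1/2)$ with the following property. If $f\in\cP(\kappa,\delta)$ satisfies $\|f\|_{2r_0}\le M$ and is $(\eta,A_0)$-reducible for some $\eta\le\min(\eta_1,1/\kappa)$, then $f$ is strongly almost reducible.

In particular, $f\in\cP(\kappa,\delta)$ is strongly almost reducible if, for arbitrarily small $\eps$, there is a map $g$ satisfying the hypotheses of Proposition \ref{key} with $r=r_0$.
\end{prop}

\begin{proof}
Take $\eta_1<1/2$ at most $\eps_0(A_0)^7$ and at most the constant $\eta_0$ of Lemma \ref{return} for $r_0$ and $M$. By that lemma and Proposition \ref{key}, $f$ is $(\eta',A_0)$-reducible for some $\eta'\le\eta^{A_0/7}\le\eta^2$. By induction, $f$ is $(\eta,A_0)$-reducible for arbitrarily small $\eta$.

Now let $A$ be arbitrary. For all sufficiently small such $\eta$, Lemma \ref{return} applies with $r=r(A)$ and $M=\|f\|_{2r(A)}$. Proposition \ref{key} then shows that $f$ is $(\eta',A)$-reducible for some $\eta'\le\eta^{A/7}$. Lemma \ref{area} concludes the proof of the first statement. The second follows from the first and Proposition \ref{key} with $A=A_0$.
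\end{proof}

\subsection{Proof of Theorem \ref{local}}
Take $r=2r_0$ and $c=\eta_1(2,\delta)/2$. Choose the lift of $f$ that is $c/\kappa$-close to a translation. Since $\omega$ is the mean of $f-\id$, we have $|f-T_\omega|_r\le\eta$ with $\eta=2c/\kappa$. So $\|f\|_r\le2$, and $f$ is $(\eta,A_0)$-reducible with $h=\id$. Proposition \ref{crit} applies.\qed

\subsection{Proof of Theorem \ref{global}}
We use the following result of Avila, Fayad, Le Calvez, Xu and Zhang, in the form recalled in \cite[Theorem 7]{WZ}.

\begin{thm}[\cite{AFLXZ}]\label{growth}
Let $f$ be a $C^2$ area-preserving diffeomorphism of a compact orientable surface with no hyperbolic periodic point. There are $\vartheta\in(0,1)$ and an integer $Q\ge3$ such that, for every sequence of integers with $n_0\ge Q$ and $n_{j+1}\ge Q^{n_j}$, we have $\ln|Df^{n_j}|_0\le\vartheta^jn_j$ for all $j$.
\end{thm}

Our map $f$ has no periodic point. Let $Q_0=Q$ and $Q_{j+1}=Q^{Q_j}$. Applying Theorem \ref{growth} to a sequence beginning with $Q_0,\dots,Q_{j-1},i$, we see that $\ln|Df^i|_0\le\vartheta^ji$ whenever $i\ge Q_j$. Put
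\[
\Lambda(q)=q\max_{0\le i\le q}|Df^i|_0.
\]
Treating separately $i\ge Q_{j-1}$ and $i<Q_{j-1}$, we get
\begin{equation}\label{Lambda}
\ln\Lambda(q)\le\vartheta^{j-1}q+O(\ln q)\qquad\text{for }Q_j\le q<Q_{j+1},\ j\ge1.
\end{equation}

We claim that $\ln q_{k+1}/\ln\Lambda(q_k)$ is unbounded as $k\to\infty$. Suppose not. Call $k$ a \emph{jump} if $\ln q_{k+1}>\sqrt{q_k}$. The sum of $q_k^{-1}\ln q_{k+1}$ over the other indices converges, since $q_k$ grows exponentially. If $k<k'$ are large jumps, then $q_{k'+1}>\exp\exp(\sqrt{q_k}/2)>Q^{q_k}$. So for large $j$, at most two jumps $k$ have $q_k\in[Q_j,Q_{j+1})$. By \eqref{Lambda}, each of them contributes $O(\vartheta^j+q_k^{-1}\ln q_k)$. The whole series therefore converges, contrary to the hypothesis.

By the claim and \eqref{dir}, there is a sequence of denominators $q\to\infty$ along which $\nu=q\omega-p$, for suitable $p\in\Z^2$, satisfies
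\[
|\nu|=O(\Lambda(q)^{-t})\qquad\text{for every }t.
\]
Let $g=f^q-p$ and $\eps=|\nu|^{(1-\delta)/7}$. The map $g$ satisfies \eqref{devg} with $K=\kappa q^\delta\le\kappa\Lambda(q)$, which gives (a) for large $q$. Proposition \ref{upper} gives
\[
|g-\id|_0\le32\kappa^2\Lambda(q)^3|\nu|^{(1-\delta)/6}\le\eps,
\]
which is (b). Lemma \ref{iter}(2) gives $\|g\|_s=O(\Lambda(q)^{5s})$, and hence (c) with $r=r_0$. We conclude by Proposition \ref{crit}.\qed

\section{Proofs of Corollary \ref{cons} and Theorem \ref{equiv}}\label{sec:last}

\subsection{Proof of Corollary \ref{cons}}
Fix $s\ge1$. Take $A$ large, $\eta$ small, and $H$ such that $F=HfH^{-1}$ satisfies $|F-T_\omega|_{s+1}\le\eta$ and $\|H^{\pm1}\|_{s+1}\le\eta^{-1/A}$. For torus maps $G_1,G_2$ with $\|G_i\|_s\le2$, the chain rule gives
\begin{equation}\label{conj}
|H^{-1}G_1H-H^{-1}G_2H|_s\le C_s\,\eta^{-C_s/A}\,|G_1-G_2|_s.
\end{equation}

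(1) Apply \eqref{conj} with $G_1=F$, and with $G_2$ equal to $T_\omega$ or to a rational translation within $\eta$ of it.

(2) We may assume that $\gamma>0$. Let $q$ be the largest $q_k\le\eta^{-2/3}$; it tends to infinity as $\eta\to0$. By \eqref{dir} and Lemma \ref{iter}(1), $|F^q-p-\id|_s=O(\eta^{1/3})$ for some $p\in\Z^2$. If $A$ is large and $\eta$ is small, \eqref{conj} gives $|f^q-p-\id|_s\le\eta^{2\gamma/3}\le q^{-\gamma}$.

(3) Diophantine means that $\|\langle k,\omega\rangle\|_\T\ge c|k|^{-t}$ for some $c,t>0$ and all $k\ne0$. A smooth pseudo-rotation with Diophantine rotation vector $\omega$ that is sufficiently $C^\infty$-close to $T_\omega$ is smoothly conjugate to $T_\omega$, by a conjugacy isotopic to the identity \cite[Annexe]{He}, \cite{Ka}. This applies to $F$, so $f=H_0^{-1}T_\omega H_0$ for a smooth $H_0$ isotopic to the identity. If $h$ is a semi-conjugacy homotopic to the identity, then $h\circ H_0^{-1}-\id$ is a continuous $T_\omega$-invariant function. It is therefore constant.

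(4) We use the criterion of Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR}. It gives M\"obius disjointness provided that, for each invariant probability $\mu$ and each $\phi$ in a dense subset of $C(\T^2)$, there are $a>0$ and a sequence $q\to\infty$ with
\[
\sum_{|j|\le q^a}\|\phi\circ f^{jq}-\phi\|^2_{L^2(\mu)}\to0.
\]
By (2) there is a sequence $q\to\infty$ with $d_{C^0}(f^{jq},\id)\le|j|q^{-1/3}$ for all $j$. So the criterion holds for every Lipschitz $\phi$, with $a=1/10$.\qed

\subsection{Proof of Theorem \ref{equiv}}
Take $r=r_0+1$, with $r_0$ computed for $\delta=0$. By Corollary \ref{cons}(2), condition (1) implies (2) and (4). Clearly (2) implies (3).

(3)$\Rightarrow$(1). Some sequence of iterates $f^{n_j}$, with $n_j$ increasing, is bounded in $C^r$. So are their inverses, since $f$ preserves area. After passing to a subsequence they converge in $C^{r_0}$, and then $f^{n_{j+1}-n_j}\to\id$ in $C^{r_0}$. Let $g$ be the lift of this iterate that is close to the identity, and let $\eps=|g-\id|_0$. For large $j$ the hypotheses of Proposition \ref{key} hold with $r=r_0$, and Proposition \ref{crit} applies.

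(4)$\Rightarrow$(1). For the denominators $q=q_k$ in (4), put $g=f^q-p_k$, $\nu=q\omega-p_k$ and $\eps=|\nu|^{1/7}$. By \eqref{dir}, $\|g\|_r=O(|\nu|^{-1/100})$. Proposition \ref{upper} gives $|g-\id|_0=O(|\nu|^{1/6-1/100})$. So (a), (b) and (c) hold for large $k$, and Proposition \ref{crit} applies.

(2)$\Rightarrow$(5). The $C^\infty$ closure of $\{f^n:n\in\Z\}$ is a non-discrete Polish subgroup of $Z(f)$, so it is uncountable. Suppose that $g=\lim f^{n_j}$ satisfies $\rho(g)=0$. Then $\|n_j\omega\|_{\T^2}\to0$, while $|Df^{n_j}|_0$ stays bounded. Proposition \ref{upper} with $K=\kappa$ shows that $g=\id$. Hence $\rho$ is injective on this subgroup.

(5)$\Rightarrow$(1). Choose one element of $Z(f)$ for each value of $\rho$. An uncountable subset of a separable metric space has a non-isolated point. Taking quotients, we find elements $g\in Z(f)$ with $\rho(g)\ne0$ that are arbitrarily $C^\infty$-close to the identity. Take the lift of $g$ close to the identity, and let $\nu\neq0$ be the mean of $g-\id$. This lift commutes with $f$, since $gf$ and $fg$ differ by an integer vector and have the same mean displacement.

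We bound the deviations of $g$ as in \cite[Lemma 4]{WZ}. For $w=g^n-\id$ and $k\ge1$,
\[
w\circ f^k-w=(f^k-\id)\circ g^n-(f^k-\id)
\]
has norm at most $2\kappa$. As $\omega$ is totally irrational, $f$ is topologically transitive \cite[Theorem D]{J}. So the image of $w$ has diameter at most $2\kappa$. The mean of $w$ is $n\nu$, and hence $|g^n-T_{n\nu}|_0\le2\kappa$. Proposition \ref{crit} applies once more, with $\eps=|g-\id|_0$.\qed

\end{document}
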